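\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\ot}{\mathcal O^t_\theta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\title{\bf An existence theorem for tempered solutions of non-linear
differential equations on complex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

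\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a non-constant polynomial in $u,u',\dots,u^{(r)}$ whose
coefficients are meromorphic at $0\in\C$. We prove that a punctured
neighborhood of $0$ is covered by finitely many sectors, on each of which
$F=0$ has a tempered holomorphic solution. Nothing is assumed on the order,
the degree or the singularity, and no formal solution is supposed to be
given. More generally, in the stalk of the sheaf of tempered holomorphic
functions at a direction, any symmetric differential subfield of finite rank
is contained in a subfield where every such equation has a solution.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

At a singular point, a linear ordinary differential equation can be solved
with polynomial growth on small sectors. In \cite{Mo}, G.~Morando carried
this fact to the subanalytic site of \cite{KS} and deduced the
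constructibility of tempered solutions on curves. The corresponding theory of
holonomic systems is now available in any dimension (\cite{DK}).

For non-linear equations, the existence theorems on sectors are conditional.
The theorem of J.-P.~Ramis and Y.~Sibuya (\cite{RS}) starts from a formal
power series solution, and there may be none. W.~Strodt (\cite{St}) looked
instead for solutions asymptotic to products of powers of iterated
logarithms. His results, and those of E.~W.~Chamberlain and S.~Bank
(\cite{Ch}, \cite{Ba}), apply to restricted classes of equations. For first
order equations, W.~Strodt and R.~K.~Wright (\cite{SW}) studied the
adjunction of solutions to fields of germs on sectors.

Unconditional results are known in two other settings. Solutions always exist
in fields of formal transseries, by J.~van der Hoeven (\cite{vdH01}) and by
M.~Aschenbrenner, L.~van den Dries and J.~van der Hoeven (\cite{ADH17}). They
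also exist in complexified Hardy fields, that is, on a real half-line
(\cite{vdH09}, \cite{ADH23}). These theorems provide neither a sector of
holomorphy nor a bound away from the half-line.

Here we prove the unconditional theorem on sectors.

\medskip\noindent\textbf{Theorem A.} \emph{Let
$F\in\C(\{z\})[u,u',\dots,u^{(r)}]$ with $F\notin\C(\{z\})$. Every direction at
$0$ is contained in an open sector on which $F=0$ has a holomorphic solution
bounded by a power of $|z|^{-1}$.}\medskip

No direction is excluded. Theorem A is a particular case of a statement on
fields. Denote by $\ot$ the ring of germs of tempered holomorphic functions
on open sectors containing the direction $\theta$. Call a subfield of $\ot$
\emph{symmetric} if it is stable under Schwarz reflection in the ray of
direction $\theta$. Its \emph{rank} is that of the valuation measuring growth
along the ray.

\medskip\noindent\textbf{Theorem B.} \emph{Let $\cK\subset\ot$ be a symmetric
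differential field of finite rank containing $\C(z)$. There exists a symmetric
differential field $\cK'$, with $\cK\subset\cK'\subset\ot$, in which every
non-constant differential polynomial over $\cK'$ in one unknown has a
zero.}\medskip

This gives an adjunction theorem in every order. The coefficients need not
have asymptotic power series. For instance, they can be any holomorphic
functions definable in a polynomially bounded o-minimal structure.

We take the existence of formal solutions from \cite{ADH17}, and we turn
them into holomorphic functions one at a time, always using an equation of
minimal complexity. This scheme goes back to I.~Kaplansky (\cite{Ka}), and it
is used on the real line in \cite{vdH09} and \cite{ADH23}. The idea that
minimality makes the linear part dominate is taken from the normalization
theory of \cite{ADH24}; we give a direct proof of the version that we need.
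The difficulty proper to sectors comes from the rapidly oscillating solutions
of the linearized equation. They are harmless on the ray and huge on one side
of it. We deal with them by integrating along an edge of the sector, where
the symmetry of the field provides the necessary sign.

The hypothesis that the coefficients lie in a field cannot be dropped (Remark
\ref{sharp}). We do not know whether Theorem B holds in infinite rank.

The paper is organized in four sections.

\textbf{Section \ref{S1}} is algebraic. After a review of $H$-fields, we
reduce linear systems to triangular form and we analyze minimal equations.

\textbf{Section \ref{S2}} introduces fields of tempered holomorphic germs and
contains the estimates for linear equations over them.

\textbf{Section \ref{S3}} solves the minimal equations and proves Theorem B.

\textbf{Section \ref{S4}} derives Theorem A, its form on the subanalytic
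site, and some complements.

\section{Valued differential fields}\label{S1}

The first subsection collects the results that we quote. The second one deals
with linear systems. In the third one we attach a well-behaved equation to a
differentially algebraic element.

\subsection{Review on $H$-fields}

Our reference is \cite{ADH17}. Every ordered field $E$ below contains $\R$
and carries the valuation $v$ whose ring is the convex hull of $\R$. We
extend $v$ to $E[i]$, and to vectors and matrices by taking the minimum over
the entries. We write $f\preceq g$, $f\prec g$, $f\asymp g$ for $vf\ge vg$,
$vf>vg$, $vf=vg$ respectively, and $f\sim g$ for $f-g\prec g$. The
\emph{rank} of $E$ is the number of non-zero convex subgroups of its value
group. An extension is \emph{immediate} if it has the same value group. The
field $E$ is \emph{spherically complete} if every chain of closed balls
$\{f;\ f-a\preceq b\}$ has a common point.

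An \emph{$H$-field} will be an ordered differential field with field of
constants $\R$, such that $f>\R$ implies $f'>0$. Set $f^\dagger=f'/f$. In an
$H$-field,
\begin{equation}\label{H}
f\preceq1,\quad 0\ne g\not\asymp1\quad\Longrightarrow\quad f'\prec g^\dagger .
\end{equation}
It is \emph{grounded} if there is $t$, with $0<t\prec1$, such that
$t^\dagger\preceq g^\dagger$ for all such $g$. A \emph{Hardy field} is a
differential field of germs of real functions at $+\infty$, here always
containing $\R$. It is an $H$-field. The real closure of an $H$-field (resp.
of a Hardy field) is again one.

In the next statement, (i) is the main theorem of \cite{ADH18}, and (ii) is
\cite[Lemma 10.2.3]{ADH17}; the orderings are supplied by
\cite[\S10.5]{ADH17}. Part (iii) is the conjunction of
\cite[11.7.15, 15.0.1, 14.5.7, 14.5.3]{ADH17}.

\begin{thm}\label{quoted}
\begin{enumerate}
\item[(i)] Every $H$-field has a spherically complete immediate $H$-field
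extension.
\item[(ii)] Let $E$ be a real closed grounded $H$-field, with $t$ as above.
Adjoin a transcendental $\ell$ such that $\ell'=-t^\dagger$ and
$\R<\ell<\{f\in E;\ f>\R\}$. Then $E(\ell)$ is an $H$-field.
\item[(iii)] Let $E$ be a real closed $H$-field with surjective derivation,
which is an increasing union of grounded spherically complete $H$-subfields.
Then every non-constant differential polynomial over $E[i]$ in one unknown
has a zero in $E[i]$.
\end{enumerate}
\end{thm}

We also need the ultrametric fixed point theorem.

\begin{thm}[See \cite{PC}]\label{fixed}
Let $E$ be spherically complete, and let $\Psi$ map a closed ball of $E$ or of
$E[i]^r$ to itself. If $\Psi f-\Psi g\prec f-g$ whenever $f\ne g$, then $\Psi$
has a unique fixed point.
\end{thm}

\begin{notation}\label{setting}\rm
Until the end of this section, $K$ is a real closed Hardy field of rank
$n+1\ge1$, and $M$ is a spherically complete immediate $H$-field extension of
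$K$. In particular $M$ is real closed. Let
$\Gamma_0\supsetneq\dots\supsetneq\Gamma_{n+1}=0$ be the convex subgroups of
the value group. Choose $t_j\in K$ with $0<t_j\prec1$ and
$vt_j\in\Gamma_j\setminus\Gamma_{j+1}$. We use the derivation
$$\delta f:=f'/\varphi,\qquad \varphi:=-t_n^\dagger>0 .$$
For $0\le j\le n$, set
$$\cA_j:=\{f\in M[i];\ f\preceq t_j^{-N}\text{ for some }N\},\qquad
w_j(f):=\sup\{q\in\Q;\ f\preceq t_j^q\},$$
and set $\cA_{n+1}:=\{f;\ f\preceq1\}$. The map
$w_j:\cA_j\to\R\cup\{\infty\}$ is a valuation, except that it may be infinite
on non-zero elements. One has $\{w_j\ge0\}=\cA_{j+1}$, and $w_j(f)>0$ implies
$f\prec1$. A lower bound for $w_j(f)$ always includes the assertion
$f\in\cA_j$.
\end{notation}

\begin{lem}\label{small}
Let $0\ne f\in M[i]$.
\begin{enumerate}
\item[(i)] If $f\preceq1$, then $\delta f\prec1$. If $f\not\asymp1$, then
$\delta f\succeq f$.
\item[(ii)] If $j\le n$ and $f\in\cA_j$, then $w_j(\delta f)\ge w_j(f)$.
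\end{enumerate}
\end{lem}

\pf (i) The first assertion is \eqref{H}. For the second one, write $f=gu$
with $g\in K$ and $u\asymp1$. Then $\delta f/f-\delta g/g\prec1$. By
l'H\^opital's rule, $g^\dagger/t_n^\dagger$ has the same limit as
$\log|g|/\log t_n$, and this limit is not $0$.

(ii) This is clear if $f\asymp1$. Otherwise let $g=f^{\pm1}\prec1$. Applying
(i) to $g^{1/N}$ gives $\delta f/f\prec g^{-1/N}$ for all $N\ge1$. If $w_j(f)$
is finite, it follows that $w_j(\delta f/f)\ge0$. If it is infinite, we use
$\delta f\prec f^{1/2}$.
\epf

By (i), $K$ and $M$ are grounded.

\subsection{Linear systems}

The substitution $Y=TV$ changes the system $\delta Y=AY$ into
$\delta V=T[A]V$, where $T[A]:=T^{-1}AT-T^{-1}\delta T$. A matrix over $K[i]$
is \emph{reduced} if it is upper triangular and its off-diagonal entries lie
in $\C$. The next proof iterates the classical splitting procedure
(\cite{Wa}).

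\begin{prop}\label{reduction}
Let $0\le j\le n+1$ and $A\in gl(r,\cA_j)$. Assume that the entries of $A$
lie in $K[i]$, or that $j\le n$ and they are $w_j$-limits of elements of
$K[i]$. There exist $T\in GL(r,\cA_j\cap K[i])$ and a reduced matrix $U$ such
that $T[A]-U\prec1$.
\end{prop}

\pf We use descending induction on $j$. For $j=n+1$, triangularize the
residue of $A$ by a constant matrix.

Let $j\le n$ and $w=w_j$. Let $k$ be the completion of the field
$(\cA_j\cap K[i])/\{w=\infty\}$. Its value group is divisible and its residue
field is algebraically closed. By Lemma \ref{small}, $\delta$ induces a
non-zero derivation of $k$ which does not lower $w$.

We claim that every system over $k$ is equivalent to a block diagonal one,
with blocks of the form $aI+A_1$, $w(A_1)\ge0$. Argue by induction on $r$.
After subtracting a scalar matrix, we may assume that the trace is zero. In
any other basis the trace is then a logarithmic derivative, so it has
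$w\ge0$. Take a cyclic vector $e$ of the associated module, with
$\delta^re=\sum_{l<r}b_l\delta^le$, and take $\sigma\in k$ with
$$w(\sigma)=\min\bigl(0,\ \min_l w(b_l)/(r-l)\bigr).$$
In the basis $(\sigma^{-l}\delta^le)$ the matrix has the form $\sigma C+D$,
where $w(C),w(D)\ge0$ and $C$ is a companion matrix. If $w(\sigma)=0$, we are
done.

If $w(\sigma)<0$, the residue of $C$ has trace zero and is not nilpotent.
Hence it has two distinct eigenvalues. A change of basis over the valuation
ring brings the matrix to the form $\sigma(\mathrm{diag}(C_1,C_2)+E)$, where
$w(E)>0$ and the residues of $C_1,C_2$ have disjoint spectra. The graph
$Y_1=ZY_2$ is invariant if
$$C_1Z-ZC_2=\sigma^{-1}\delta Z-E_{12}-E_{11}Z+ZE_{22}+ZE_{21}Z .$$
The left-hand side is an invertible operator over the valuation ring. By the
contraction principle there is a solution with $w(Z)\ge w(E)$. In the same
way there is an invariant graph over $Y_1$. The system splits, and the claim
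follows.

Apply the claim to the image of $A$, and approximate all the data by
elements of $K[i]$. We obtain $T_1\in GL(r,\cA_j\cap K[i])$ such that, up to
an error with $w>0$, $T_1[A]$ is block diagonal with blocks $aI+A_1$ over
$K[i]$, where $A_1$ has entries in $\cA_{j+1}$. Now apply the induction
hypothesis to each $A_1$. The new change of basis is invertible over
$\cA_{j+1}$, so the error keeps $w>0$.
\epf

\begin{lem}\label{scalar}
Let $a\in K[i]$. There exist $m\in K$ and a $\C$-linear map $g:M[i]\to M[i]$
such that $gf\preceq f$ and $(\delta-a)gf-f\in\C m$ for all $f$. If $a=0$, one
can take $m=1$.
\end{lem}

\pf Call $h\ne0$ resonant if $(\delta-a)h\prec h$. If there is no such $h$,
set $m=0$ and $\pi=0$. Otherwise, by Lemma \ref{small} (i), there is
$m\in K$ such that $h$ is resonant exactly when $h\asymp m$. In this case
choose a $\C$-linear form $\pi$ on $M[i]$ with $\pi(m)=1$ and $\pi(h)=0$ for
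$h\prec m$. Set
$$Sh:=(\delta-a)\bigl(h-\pi(h)m\bigr)+\pi(h)m .$$
The identity $(\delta-a)(\eta h)=\eta(\delta-a)h+h\delta\eta$ and Lemma
\ref{small} (i) give the following. If $h$ is resonant, then $Sh\sim h$. If
$h\neq0$ is not resonant, then $Sh\sim(\delta-a)h\succeq h$. Moreover $v(Sh)$ is a strictly
increasing function of $vh$.

For any $f\ne0$ there is $h$ with $Sh\sim f$. Indeed, take $h=f$ if $f$ is
resonant. Otherwise let $b=(\delta-a)f/f\succeq1$ and $h=f/b$. Then
$(\delta-a)h=f(1+\delta(1/b))\sim f$, and $h$ is not resonant.

Given $f$, the sets $\{h_1;\ f-Sh_1\preceq f-Sh\}$, for $h\in M[i]$, therefore
form a chain of closed balls. At a common point $h_*$ the error $f-Sh_*$
cannot be made smaller, hence it is zero. So $S$ is bijective, and
$g:=(1-m\pi)S^{-1}$ has the required properties.
\epf

\begin{cor}\label{formalinv}
Let $U$ be reduced, $B\in gl(r,M[i])$, $B\prec1$. There exists a $\C$-linear
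endomorphism $\cG$ of $M[i]^r$ such that $\cG f\preceq f$ and
$(\delta-U-B)\cG f-f\in K[i]^r$ for all $f$.
\end{cor}

\pf For $B=0$, Lemma \ref{scalar} and back substitution give a map $\cG_0$.
By Theorem \ref{fixed}, $1-B\cG_0$ is bijective, and it preserves $v$. Take
$\cG=\cG_0(1-B\cG_0)^{-1}$.
\epf

\subsection{Minimal equations}\label{minimal}

Let $y\in M\setminus K$. Since $M$ is immediate, $v(y-K)$ has no largest
element. Let $j\le n$ be the largest index such that a non-empty final segment
of $v(y-K)$ lies in a coset of $\Gamma_j$. Replace $y$ by $(y-u_0)/m_0$, where
$u_0,m_0\in K$ and $v(y-u_0)=vm_0$ belongs to that segment. Write $t:=t_j$ and
$w:=w_j$. The numbers $w(y-u)$, for $u\in K\cap\cA_j$, are now finite, and
they do not attain their supremum
$$\lambda_0\in\,]0,\infty] .$$
We say that $u\in K$ is \emph{close to $y$} if $w(y-u)$ is close to
$\lambda_0$.

We regard a differential polynomial $H$ over $K$ as a polynomial in the
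variables $Y_k=\delta^kY$. Its partial derivatives are denoted by
$\partial_kH$ and $H^{(\alpha)}$. For $d=(d_0,d_1,\dots)$, we write $H(y+d)$
for its value at $Y_k=\delta^ky+d_k$. The \emph{complexity} of $H$ is the
triple formed by its order $r$, its degree in $Y_r$ and its total degree. We
order complexities lexicographically, with the constants first.

\begin{df}
$H$ is \emph{stable} if $H(y)\ne0$ and, for some $\lambda<\lambda_0$,
\begin{equation}\label{stable}
w\bigl(H^{(\alpha)}(y)/H(y)\bigr)\ge-|\alpha|\lambda\qquad\text{for all }\alpha .
\end{equation}
\end{df}

If $H$ is stable and $w(d)>\lambda$, Taylor's formula gives
\begin{equation}\label{taylor}
w\bigl(H(y+d)/H(y)-1\bigr)\ge w(d)-\lambda ,
\end{equation}
and \eqref{stable} remains true at $y+d$. In particular, any $y_1\in M$ with
$w(y_1-y)\ge\lambda_0$ lies outside $K$, and it defines the same $\lambda_0$
and the same stable polynomials as $y$.

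Products of stable polynomials are stable. For $c\in K[i]$, the polynomial
$Y-c$ satisfies \eqref{stable}, because $y-c\succeq y-\Re c$. Hence all
non-zero polynomials of order $0$ are stable.

Assume from now on that $y$ is differentially algebraic over $K$. Then some
non-zero polynomial is not stable. We call \emph{minimal} such a polynomial
$G$ of least complexity. Let $r\ge1$ be its order and $a_k:=\partial_kG$. Every
non-zero $a_k$ is stable. We multiply $G$ by an element of $K$ so that the
largest of the $a_k(y)$ is $\asymp1$. Choose $\lambda_1\in\,]0,\lambda_0[$
such that \eqref{stable} holds, with $\lambda=\lambda_1$, for all non-zero
$a_k$. Then
\begin{equation}\label{coeff}
w\bigl(G^{(\alpha)}(u)\bigr)\ge-(|\alpha|-1)\lambda_1\qquad(|\alpha|\ge1)
\end{equation}
for $u=y$, and hence for all $u\in M$ with $w(y-u)>\lambda_1$. For such $u$,
set
$$L_u:=\delta^r+\sum_{k<r}\frac{a_k(u)}{a_r(u)}\,\delta^k ,$$
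and let $A(u)$ be the companion matrix of $L_u$.

\begin{lem}\label{top}
One has $w(G(y))\ge\lambda_0$. Moreover $w(a_r(y))$ is finite, and it is zero
if $\lambda_0<\infty$.
\end{lem}

\pf If the first assertion failed, \eqref{coeff} would show that $G$ is
stable.

Suppose that the second one fails. Then $a_r(y)\prec1$, so $a_k(y)\asymp1$
for some $k<r$. We can also choose $u\in K$ such that $\lambda:=w(y-u)>\lambda_1$
and $w(a_r(y))+\lambda\ge\lambda_0$. Let $H$ be obtained from $G$ by
substituting $\delta^ru$ for $Y_r$. Taylor's formula in $Y_r$ and the
stability of $a_r$ give
$$w\bigl(H(y)-G(y)\bigr)\ge w(a_r(y))+\lambda\ge\lambda_0 .$$
Thus $w(H(y))\ge\lambda_0$. On the other hand $\partial_kH(y)\asymp1$, by
\eqref{taylor}. So $H$ is non-zero and not stable, and its order is less than
$r$. This contradicts the minimality of $G$.
\epf

\begin{lem}\label{gauge}
There exist $T\in GL(r,K[i])$, a reduced matrix $U$ and a real $\rho_0\ge0$,
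with $\rho_0=0$ if $\lambda_0<\infty$, such that
$$w(T),\ w(T^{-1}),\ w\bigl(1/a_r(u)\bigr)\ \ge\ -\rho_0,\qquad T[A(u)]-U\prec1 ,$$
for $u=y$ and for all $u\in K$ close enough to $y$.
\end{lem}

\pf By \eqref{taylor},
$w(A(u)-A(y))\ge w(y-u)-\lambda_1-w(a_r(y))$. If $\lambda_0=\infty$, this tends
to infinity as $u$ approaches $y$, and we apply Proposition \ref{reduction} to
$A(y)$ with the index $j$. If $\lambda_0<\infty$, it is positive by Lemma
\ref{top}, and $w(A(u))\ge0$. We then apply Proposition \ref{reduction} to one
$A(u)$, $u\in K$, with the index $j+1$.
\epf

\begin{prop}\label{exact}
There exist $y_1\in M$ with $w(y_1-y)\ge\lambda_0$, and a minimal polynomial
vanishing at $y_1$.
\end{prop}

\pf We may assume $G(y)\ne0$. Let $\cG$ be given by Corollary \ref{formalinv}
for $B=T[A(y)]-U$. For $h\in M$, define $d=d(h)\in M^{r+1}$ by
$$(d_0,\dots,d_{r-1})=\Re\bigl(T\cG T^{-1}(0,\dots,0,h)\bigr),\qquad
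d_r=h-\sum_{k<r}\frac{a_k(y)}{a_r(y)}\,d_k .$$
Since $A(y)$ is real and $T$ has entries in $K[i]$, we have
\begin{equation}\label{defect}
\delta d_k-d_{k+1}\in K\qquad(k<r).
\end{equation}
The map $h\mapsto d(h)$ is $\R$-linear, and $d(h)\preceq ch$ for a fixed $c$
with $w(c)\ge-3\rho_0$. Write $G(y+d)=G(y)+a_r(y)h+Q(d)$, where $Q$ collects
the terms of degree at least $2$. On the ball $h\preceq G(y)/a_r(y)$, consider
$$\Psi(h):=-\bigl(G(y)+Q(d(h))\bigr)/a_r(y).$$
By Lemmas \ref{top} and \ref{gauge}, $w(d(h))\ge\lambda_0$ on this ball. By
\eqref{coeff}, $\Psi h-\Psi h_1\preceq q\,(h-h_1)$ for some $q$ with
$w(q)\ge\lambda_0-\lambda_1-4\rho_0>0$. As $\Psi(0)$ lies in the ball, Theorem
\ref{fixed} gives a fixed point. There $G(y+d)=0$.

Set $y_1=y+d_0$. By \eqref{defect}, $e_k:=\delta^ky_1-\delta^ky-d_k$ belongs
to $K$ for $k\le r$. The polynomial $G(Y_0-e_0,\dots,Y_r-e_r)$ vanishes at
$y_1$, so it is not stable. It has the same complexity as $G$.
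\epf

\section{Tempered holomorphic functions}\label{S2}

In the first subsection we show that, in a field of tempered germs,
asymptotic relations spread from the ray to sectors. In the second one we
solve reduced linear systems in weighted spaces of holomorphic functions.

\subsection{Sectorial fields}

Fix a direction $\theta$, and set $z=e^{i\theta-\zeta}$, $\zeta=s+i\tau$.
Sectors around $\theta$ become \emph{half-strips} $\{s>R,\ |\tau|<\varepsilon\}$.
A tempered function on a sector is bounded by a power of $|z|^{-1}$ on smaller
sectors. Hence $\ot$ is the ring of germs of holomorphic functions on
half-strips which are $O(e^{Ns})$ for some $N$. In Sections \ref{S2} and
\ref{S3}, a prime denotes $d/d\zeta=-z\,d/dz$. The reflection is
$f^*(\zeta)=\overline{f(\bar\zeta)}$.

\begin{df}
A \emph{sectorial field} is a differential subfield $K\subset\ot$, containing
$\R$, such that $f^*=f$ for all $f\in K$.
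\end{df}

Restriction to the real axis identifies a sectorial field with a Hardy field.
The symmetric differential subfields of $\ot$ containing $\C$ are the fields
$K[i]$, with $K$ sectorial.

\begin{lem}\label{montel}
Let $K$ be sectorial and $0\ne f\in K[i]$. There exist $\kappa\in\R$ and a
half-strip on which $f^\dagger\to\kappa$ uniformly as $s\to\infty$. In
particular,
$$f(s+i\tau)=\bigl(e^{i\kappa\tau}+o(1)\bigr)f(s).$$
\end{lem}

\pf Write $f=gu$ with $g\in K$ and $u\asymp1$. On the real axis
$u^\dagger\to0$, and $g^\dagger$ has a limit $\kappa$. This limit is finite,
because $g^{\pm1}=O(e^{Ns})$. If $f^\dagger$ is not constant, then $f^\dagger$
and $f^\dagger-1$ are invertible in $\ot$. So $f^\dagger$ omits $0$ and $1$ on
a half-strip. By Montel's theorem, its real translates form a normal family.
Every limit of translates going to infinity equals $\kappa$ on the real axis,
hence everywhere.
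\epf

It follows that $f\preceq g$ (resp. $f\prec g$) in $K[i]$ implies $f=O(g)$
(resp. $f=o(g)$) on some half-strip. We use this without further mention.

\begin{lem}\label{easy}
\begin{enumerate}
\item[(i)] The real closure of a sectorial field is sectorial.
\item[(ii)] Let $K$ be sectorial and as in Notation \ref{setting}, and let
$\ell=-\log t_n$. Then $K(\ell)$ is sectorial. It is the extension described
in Theorem \ref{quoted} (ii).
\end{enumerate}
\end{lem}

\pf (i) The discriminant of a monic irreducible polynomial over $K$ has no
zeros on some half-strip. So the roots are holomorphic there, and they are
$O(e^{Ns})$. A real algebraic germ is the restriction of one of them.

(ii) We have $\ell\to+\infty$, and $\ell^k=o(f)$ for all $k$ and all $f\in K$
with $f\succ1$. Also $\ell(s+i\tau)/\ell(s)\to1$ by Lemma \ref{montel}. Hence,
in a non-zero sum $\sum f_k\ell^k$, one term dominates the others on a
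half-strip. The sum is therefore invertible in $\ot$.
\epf

\subsection{Linear equations on half-strips}

Let $K$ be a real closed sectorial field of finite positive rank, with
$\varphi$ and $\delta$ as in Notation \ref{setting}. Note that $\varphi$ is
bounded and $\int^\infty\varphi=\infty$. Fix $t\in K$ with $0<t\prec1$. For
$0<\chi<\pi/2$, set
$$\Omega_R:=\{R+\xi;\ |\Im\xi|\le\varepsilon,\ |\Im\xi|\le\tan\chi\cdot\Re\xi\}.$$
Let $\cE_\mu$ be the Banach space of continuous functions $h$ on $\Omega_R$,
holomorphic in the interior, such that $\|h\|_\mu:=\sup|h|\,|t|^{-\mu}<\infty$.

Let $U$ be a reduced matrix. A real number is \emph{exceptional} if it is the
limit of $\Re a\big/(\delta t/t)$ for some diagonal entry $a$ of $U$; here
$\Re a\in K$. There are at most $r$ exceptional numbers. For any other
$\mu$, we have $\Re a-\mu\,\delta t/t\succeq\delta t/t\succeq1$.

\begin{prop}\label{inverse}
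Let $B\in gl(r,K[i])$ with $B\prec1$, and let $\mu$ be non-exceptional. There
exists $\chi$ such that, for any small $\varepsilon>0$ and all large $R$, the
operator $\delta-U-B$ has a right inverse $\cE_\mu^r\to\cE_\mu^r$ whose norm is
bounded independently of $R$.
\end{prop}

\pf First let $r=1$, $U=a$ and $B=0$. After dividing the unknown and the
datum by $t^\mu$, we must solve $h'-ch=\varphi f$ in $\cE_0$. Here
$$c=\varphi\,(a-\mu\,\delta t/t)=p+iq,\qquad p,q\in K,\quad p\succeq\varphi .$$
Let $C$ be a primitive of $c$. We shall join each $\zeta\in\Omega_R$ to a fixed
point of $\Omega_R$, or to $+\infty$, by a path $\gamma_\zeta\subset\Omega_R$
along which
\begin{equation}\label{path}
d\Re C(\xi)\ge\eta\,|\varphi(\xi)|\,|d\xi| ,
\end{equation}
with $\eta>0$ independent of $\zeta$ and $R$. Then
$$h(\zeta):=-\int_{\gamma_\zeta}e^{C(\zeta)-C(\xi)}\varphi(\xi)f(\xi)\,d\xi$$
is a holomorphic solution, and $\|h\|_0\le\|f\|_0/\eta$. For infinite paths the
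convergence is locally uniform, since $\int^\infty\varphi=\infty$.

\emph{First case}: $q\preceq p$. The limit of $c(s)/|c(s)|$ is not purely
imaginary. By Lemma \ref{montel}, for small $\chi,\varepsilon$ and large $R$,
the quotient $\Re(ce^{i\beta})/|c|$ has the sign of $p$ and is bounded away from
$0$, on $\Omega_R$ and for $|\beta|\le\chi$. If $p>0$, let $\gamma_\zeta$ be the
horizontal half-line. If $p<0$, let it be the segment from $\zeta$ to $R$.

\emph{Second case}: $p\prec q$. Here $\chi$ is arbitrary. By reflection we
may assume $q<0$. By Lemma \ref{montel},
$$\Re\bigl(c(s+i\tau)e^{i\chi}\bigr)=|q(s)|\bigl(\sin(\chi+\kappa\tau)+o(1)\bigr).$$
So, for small $\varepsilon$, \eqref{path} holds in the direction $e^{i\chi}$.
We follow this direction from $\zeta$ up to the upper edge $\tau=\varepsilon$.
This segment stays in $\Omega_R$. On the upper edge, since $p$ and $q$ are real
on the real axis,
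\begin{align*}
\Re c(s+i\varepsilon)&=\Re p(s+i\varepsilon)-\int_0^\varepsilon\Re q'(s+i\tau)\,d\tau\\
&=\bigl(\cos\kappa_1\varepsilon+o(1)\bigr)\,p(s)
-\Bigl(\int_0^\varepsilon\cos\kappa_2\tau\,d\tau+o(1)\Bigr)\,q'(s),
\end{align*}
by Lemma \ref{montel} applied to $p$ and $q'$. Take $\varepsilon$ small. If
$q'\preceq p$, the first term dominates. If $q'\succ p$, the second one does.
In both cases, for large $s$, $\Re c(s+i\varepsilon)$ has a constant sign and
its modulus is at least a constant times $\varphi(s)$. If the sign is positive,
we continue along the edge to $+\infty$. Otherwise we continue to the left
endpoint of the edge. This gives \eqref{path}.

For general $r$, choose $\chi$, and then $\varepsilon$, suitable for all the
diagonal entries. Back substitution gives a right inverse of $\delta-U$. Since
$\sup_{\Omega_R}|B|\to0$, a Neumann series takes care of $B$.
\epf

The next two lemmas will be used to improve the decay of a given solution.

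\begin{lem}\label{decay}
Assume that $[\mu,\mu']$ contains no exceptional number. Let $B$ be a
continuous matrix function on a real half-line, tending to $0$. If $V$ is of
class $\mathcal C^1$, $V=O(t^\mu)$ and $f:=(\delta-U-B)V=O(t^{\mu'})$, then
$V=O(t^{\mu'})$.
\end{lem}

\pf Let $a$ be a diagonal entry of $U$. The sign of $\Re a-\nu\,\delta t/t$ is
the same for $\nu=\mu$ and $\nu=\mu'$. On $[R,\infty[$, integrate from
$\infty$ if it is positive, and from $R$ if it is negative. This defines a
right inverse of $\delta-a$ which is bounded for both weights $t^\mu$ and
$t^{\mu'}$, uniformly in $R$. A non-zero solution of $\delta h=ah$ is not
$O(t^\mu)$ in the first case, and it is $O(t^{\mu'})$ in the second one.

By back substitution, $\delta-U$ has a right inverse $\cG$ bounded for both
weights, and every solution of $(\delta-U)W=0$ which is $O(t^\mu)$ is
$O(t^{\mu'})$. This applies to $W:=V-\cG(BV+f)$. For large $R$, the map
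$V_1\mapsto W+\cG f+\cG BV_1$ is a contraction for both weights. Its fixed
point in the smaller space must be its fixed point $V$ in the larger one.
\epf

\begin{lem}\label{spread}
Let $h$ be holomorphic and $O(t^\mu)$ on a half-strip, and $O(t^{\mu'})$ on the
real axis. For any $\nu<\mu'$, it is $O(t^\nu)$ on some half-strip.
\end{lem}

\pf On a disc of small fixed radius centered at $s$, $|t|$ is comparable to
$t(s)$ by Lemma \ref{montel}. Apply the two-constants theorem to its upper and
lower halves. The harmonic measure of the diameter at $s+i\tau$ does not
depend on $s$, and it tends to $1$ as $\tau\to0$.
\epf

\section{Existence theorem}\label{S3}

We first adjoin a solution of a minimal equation to a sectorial field. The
second subsection repeats this step and proves Theorem B.

\subsection{The case of a minimal equation}

\begin{prop}\label{step}
Let $K\subset M$ be as in Notation \ref{setting}, with $K$ sectorial. Let $y$
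and $G$ be as in Subsection \ref{minimal}, and assume $G(y)=0$. Then the
ordered differential field generated by $y$ over $K$ is $K$-isomorphic to a
sectorial field.
\end{prop}

\pf We keep the notation $t,w,\lambda_0,\lambda_1$, and we take $T,U,\rho_0$
from Lemma \ref{gauge}. Increase $\lambda_1$ so that $]\lambda_1,\lambda_0[$
contains no exceptional number. Since $\rho_0=0$ when $\lambda_0$ is finite, we
can fix $\rho>\rho_0$ with $\lambda_1+10\rho<\lambda_0$.

Below, $u$ and $u_1$ denote elements of $K$ so close to $y$ that Lemma
\ref{gauge} applies and $w(y-u),\,w(y-u_1)>\lambda_1+9\rho$. Write
$$G(u+d)/a_r(u)=b_u+L_ud+Q_u(d,\delta d,\dots,\delta^rd),$$
where $Q_u$ has only terms of degree at least $2$. From $G(y)=0$ and
\eqref{coeff} we get
\begin{equation}\label{bu}
w(b_u)\ge w(y-u)-\rho_0 .
\end{equation}
On a half-strip, $T$, $T^{-1}$ and the coefficients of $L_u$ are
$O(t^{-\rho})$. The coefficients of the terms of degree $k$ of $Q_u$ are
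$O(t^{-\rho-(k-1)\lambda_1})$. Therefore
\begin{equation}\label{Qu}
\nabla Q_u=O(t^{4\rho})\quad\text{at arguments which are }O(t^{\lambda_1+5\rho}).
\end{equation}

\emph{(i) Construction of a solution.} Fix $u$, and set $\mu=\lambda_1+8\rho$.
Let $\cG$ be the right inverse of $\delta-T[A(u)]$ on $\cE^r_{\mu-\rho}$ given by
Proposition \ref{inverse}. For $h\in\cE_\mu$ with $h^*=h$, let $d_0$ be the
first component of $T\cG T^{-1}(0,\dots,0,h)$, and set $d(h)=(d_0+d_0^*)/2$.
As $L_u$ has real coefficients,
$$L_ud(h)=h,\qquad\|\delta^kd(h)\|_{\mu-3\rho}\le C\|h\|_\mu\quad(0\le k\le r),$$
with $C$ independent of $R$. Consider the map $h\mapsto-b_u-Q_u(d(h))$ on the
set of real $h$ with $\|h\|_\mu\le1$. By \eqref{Qu}, its Lipschitz constant is
$O(\sup_{\Omega_R}|t|^\rho)$. By \eqref{bu}, $\|b_u\|_\mu\to0$ as
$R\to\infty$. So it has a fixed point for large $R$. We obtain
$f:=u+d(h)\in\ot$ such that
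$$f^*=f,\qquad G(f)=0,\qquad\delta^k(f-u)=O(t^{\lambda_1+5\rho})\quad(k\le r).$$

\emph{(ii) Every approximation of $y$ approximates $f$.} We claim that, for
any $u_1$ and any $\nu<w(y-u_1)-4\rho_0$,
\begin{equation}\label{approx}
\delta^k(f-u_1)=O(t^\nu)\qquad(k\le r)
\end{equation}
on some half-strip. Set $d=f-u_1$. By (i) and Lemma \ref{small} (ii),
$\delta^kd=O(t^{\lambda_1+5\rho})$ on a half-strip, for $k\le r$. By \eqref{Qu},
the equation $G(f)=0$ reads
$$L_{u_1}d+\sum_{k\le r}q_k\delta^kd=-b_{u_1},\qquad q_k=O(t^{4\rho}).$$
Divide it by $1+q_r$. The vector $D=(\delta^kd)_{k<r}$ then satisfies
$$\delta D=\bigl(A(u_1)+O(t^{3\rho})\bigr)D+O(b_{u_1}).$$
Hence $V=T^{-1}D$ is $O(t^{\lambda_1+4\rho})$, and
$(\delta-U-B)V=O(T^{-1}b_{u_1})$ for a matrix $B$ tending to $0$. By
\eqref{bu} and Lemma \ref{decay}, $V=O(t^\nu)$ on the real axis for every
$\nu<w(y-u_1)-2\rho_0$. Passing from $V$ to $D$, and then to $\delta^rd$ by the
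equation, lowers this bound by at most $2\rho_0$. This proves \eqref{approx}
on the real axis, and Lemma \ref{spread} gives the claim.

\emph{(iii) The field generated by $f$.} Let $H\in K[Y_0,\dots,Y_r]$ be
non-zero, with $\deg_{Y_r}H<\deg_{Y_r}G$. By minimality, $H$ satisfies
\eqref{stable} for some $\lambda<\lambda_0$. Choose $u_1$ with
$w(y-u_1)-4\rho_0>\lambda$. By \eqref{taylor}, $H(y)\sim H(u_1)$. By
\eqref{approx} and Taylor's formula at $u_1$, $H(f)/H(u_1)\to1$ on a
half-strip. So $H(f)$ is invertible in $\ot$, and its sign on the real axis is
that of $H(y)$.

This applies in particular to $a_r$ and to the leading coefficient $I$ of $G$
in $Y_r$. Any $H\in K[Y_0,\dots,Y_r]$, multiplied by a power of $I$, is
congruent modulo $G$ to a polynomial of degree less than $\deg_{Y_r}G$ in
$Y_r$. Hence either $H(y)$ and $H(f)$ are both zero, or they are both
invertible and have the same sign. So $\delta^ky\mapsto\delta^kf$ defines an
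order-preserving embedding of $K(y,\dots,\delta^ry)$ in $\ot$. Finally,
differentiating $G=0$ expresses $\delta^{r+1}y$ and $\delta^{r+1}f$ by the same
rational function, with denominator $a_r$. The field is therefore stable under
$\delta$, and the embedding commutes with $\delta$.
\epf

\subsection{Existence theorem for sectorial fields}

\begin{thm}\label{realize}
Let $K\subset M$ be as in Notation \ref{setting}, with $K$ sectorial. The
ordered differential field of the elements of $M$ which are differentially
algebraic over $K$ is $K$-isomorphic to a sectorial field.
\end{thm}

\pf Consider the pairs formed by a differential field $K'$, with
$K\subset K'\subset M$, and an order-preserving differential $K$-isomorphism of
$K'$ onto a sectorial field. Zorn's lemma gives a maximal pair. We identify
$K'$ with its image. It is real closed by Lemma \ref{easy} (i), and $M$ is an
immediate extension of it.

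Suppose that some $y\in M\setminus K'$ is differentially algebraic over $K'$.
Normalize $y$ as in Subsection \ref{minimal}. Proposition \ref{exact} gives a
zero $y_1\in M\setminus K'$ of a minimal polynomial. Proposition \ref{step}
extends the isomorphism to $y_1$, which contradicts maximality.
\epf

\begin{thm}\label{main}
Let $K\ne\R$ be a sectorial field of finite rank. There exist sectorial fields
of finite rank $K\subset K_0\subset K_1\subset\cdots$, with union $K_\infty$,
such that every non-constant differential polynomial over $K_\infty[i]$ in one
unknown has a zero in $K_\infty[i]$.
\end{thm}

\pf We construct real closed fields $E_m\subset K_m\subset M_m$, where $E_m$
and $K_m$ are sectorial of finite rank, and $M_m$ is a spherically complete
immediate $H$-field extension of $E_m$.

Let $E_0$ be the real closure of $K$, and choose $M_0$ by Theorem
\ref{quoted} (i). Given $E_m\subset M_m$, let $K_m$ consist of the elements of
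$M_m$ which are differentially algebraic over $E_m$. By Theorem \ref{realize}
we identify it with a sectorial field. Let $\ell=-\log t_n$, with $t_n\in E_m$
as in Notation \ref{setting}, and let $E_{m+1}$ be the real closure of
$K_m(\ell)$. It is sectorial by Lemma \ref{easy}. It embeds in the real closure
of the $H$-field $M_m(\ell)$ of Theorem \ref{quoted} (ii). Both fields have the
value group $v(E_m^\times)\oplus\Q\,v\ell$. Let $M_{m+1}$ be a spherically
complete immediate $H$-field extension of that real closure.

Each $M_m$ is grounded. By Lemma \ref{scalar} with $a=0$, every element of
$M_m$ has the form $\delta h+c=\delta(h+c\ell)$, with $h\in M_m$ and $c\in\R$.
So the derivation of $\bigcup_mM_m$ is surjective, and Theorem \ref{quoted}
(iii) applies to this union.

Let $F$ be non-constant over $K_\infty[i]$. For large $m$, it is defined over
$K_m[i]$ and has a zero $y\in M_m[i]$. Both $y$ and $\bar y$ are differentially
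algebraic over $K_m$, hence over $E_m$. So $\Re y$ and $\Im y$ belong to $K_m$.
\epf

Theorem B follows by writing $\cK=K[i]$ and taking $\cK'=K_\infty[i]$. Since
$z\in\cK$, the derivations $d/dz$ and $d/d\zeta$ give the same differential
polynomials.

\section{Tempered holomorphic solutions}\label{S4}

We return to the variable $z$. The first subsection treats meromorphic
coefficients. The second one treats other coefficients and the limits of the
result.

\subsection{Equations with meromorphic coefficients}

The field $\C(\{z\})$ is symmetric of rank one for every direction $\theta$.
Hence Theorem A follows from Theorem B.

The proof gives more. Set $\ell_0=e^{i\theta}/z$ and $\ell_{m+1}=\log\ell_m$. In
the proof of Theorem \ref{main} we may take for $M_m$ the field of real Hahn
series in the monomials $\ell_0^{q_0}\cdots\ell_m^{q_m}$, $q_k\in\Q$. Denote by
$\mathbb L$ the union of the complexifications of these fields.

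\begin{cor}
The elements of $\mathbb L$ which are differentially algebraic over $\C(\{z\})$
form a differential field which embeds in $\ot$ over $\C(\{z\})$. The image of
a non-zero series is asymptotic, on a sector, to its dominant term. In
particular, the solution in Theorem A can be chosen to be either zero or
asymptotic to $c\,\ell_0^{q_0}\cdots\ell_m^{q_m}$, with $c\in\C^\times$ and
$q_k\in\Q$.
\end{cor}

We now state the result on the subanalytic site $X_{sa}$ of a connected complex
curve $X$; see \cite{KS} or \cite{Mo} for the sheaf $\mathcal O^t_{X_{sa}}$.

\begin{thm}
Let $F$ be a non-constant differential polynomial in one unknown, with
meromorphic coefficients on $X$. There exists a closed discrete set
$S\subset X$ with the following property. Every relatively compact subanalytic
open subset $W$ of $X$, disjoint from $S$, is a finite union of subanalytic
open sets $W_k$ such that $F=0$ has a solution in $\mathcal O^t_{X_{sa}}(W_k)$
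for each $k$.
\end{thm}

\pf Let $p\in X$. By Theorem A and the compactness of the circle of
directions, a punctured disc at $p$ is covered by finitely many sectors
carrying tempered solutions. So the set $S$ of points at which $F=0$ has no
holomorphic germ of solution is closed and discrete.

Cover $\overline W$ by finitely many small discs. We choose them so that each
one either is such a disc centered at a point of $S$, or carries a solution
holomorphic near its closure. The intersections of $W$ with the sectors and
with the discs of the second kind form the required covering.
\epf

\subsection{Complements}

\begin{cor}
Theorem A holds at the direction $\theta$ if the coefficients of $F$ are
holomorphic on a sector containing $\theta$, and definable in one polynomially
bounded o-minimal expansion of the real field.
\end{cor}

\pf The germs of such functions form a differential ring stable under
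reflection. A non-zero one has finitely many zeros, and on a smaller sector it
is bounded above and below by powers of $|z|$. So this ring is a subfield of
$\ot$. It has rank one, because every non-zero definable real germ is
asymptotic to a constant times a real power of the variable (\cite{Mi}). Apply
Theorem B.
\epf

For linear systems the right-hand side may be any tempered germ. This extends
the sectorial case of the existence theorem of \cite{Mo} beyond meromorphic
coefficients.

\begin{prop}
Let $\cK$ be as in Theorem B, and $A\in gl(r,\cK)$. Then $d/dz+A$ is surjective
on $(\ot)^r$.
\end{prop}

\pf Write $\cK=K[i]$, pass to the real closure of $K$, and take
$t=t_0=e^{-\zeta}$. By Proposition \ref{reduction} with $j=0$, it is enough to
treat $\delta-U-B$. Any given datum lies in $\cE_\mu^r$ for a sufficiently
negative non-exceptional $\mu$, if $\varepsilon$ is small and $R$ is large. So
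Proposition \ref{inverse} applies.
\epf

\begin{rem}\label{sharp}\rm
Non-linear equations do not allow arbitrary tempered data. The germ
$\cos\zeta\in\ot$ has simple zeros in every half-strip, so $u^2=\cos\zeta$ has
no solution in $\ot$. Thus the field $\cK$ in Theorem B cannot be replaced by
a symmetric differential ring.
\end{rem}

\end{document}
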